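# On the logarithmic Sobolev constant of a flat torus

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $L$ be a lattice in $\mathbb R^n$, and let $T=\mathbb R^n/2\pi L^*$ be the flat torus whose characters are the functions $e^{iv\cdot z}$ $(v\in L)$. We give $T$ its Haar probability measure. Our subject is the logarithmic Sobolev inequality
$$(\mathrm{LS})_\rho\qquad \rho\int_T g^2\log\frac{g^2}{\|g\|_2^2}\ \le\ 2\int_T|\nabla g|^2\qquad(g\in C^\infty(T))$$
and the largest constant $\rho=\rho(L)$ for which it holds. Write $H_t$ for the heat operator, which multiplies $e^{iv\cdot z}$ by $e^{-t|v|^2}$. By a theorem of Gross [5], $(\mathrm{LS})_\rho$ holds exactly when $\|H_t\|_{2\to q}=1$ for all $q\ge2$ and $t$ with $e^{2\rho t}\ge q-1$.

For the circle, and hence for $L=\mathbb Z^n$, one has $\rho=1$ (Weissler [16]). For a general lattice, $\rho$ lies between the spectral gap $\min_{v\neq0}|v|^2$ and $4n/(n+1)^2$ times that gap (Rothaus [14]); see [11] for recent estimates of the gap. These bounds leave a factor of order $n$ undecided. The heat kernel bound of Regev and Stephens-Davidowitz [13] implies $\rho\ge c\,\delta/\log^2 (2n)$, where
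$$\delta=\delta(L)=\min_{0\ne M\subset L}(\operatorname{covol}M)^{2/\operatorname{rk}M}$$
and $M$ runs over the sublattices of all ranks.

We determine $\rho$ up to a factor less than $1.64$, for every flat torus of every dimension:
$$0.72\,\delta(L)\ \le\ \rho(L)\ \le\ 1.18\,\delta(L)$$
(Theorem 1 in Section 2). We also show that $H_t$ is a contraction from $L^2$ to $L^q$ by the time $(1+o(1))\log q/2\delta$ as $q\to\infty$, uniformly in $L$ and $n$. Here the leading constant is best possible (Theorem 2 in Section 2).

The proof begins by producing extremal functions whose Fourier coefficients satisfy correlation inequalities (Proposition 1 in Section 3). For measures of this kind we bound the mass at the origin in terms of the second moment (Theorem 3 in Section 3, proved in Section 5). The main step is a lower bound for their covariance, which comes from a matrix-valued heat equation (Proposition 2 in Section 4).

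## §2. Explicit bounds for flat tori

We first fix some notation. Quadratic forms are identified with symmetric matrices, and $Q[v]=v^{\mathsf T}Qv$. For a positive definite form $Q$, let $\det(Q|M)$ be the Gram determinant of a sublattice $M$, and put
$$\delta(L,Q)=\min_{M\ne0}\det(Q|M)^{1/\operatorname{rk}M}.$$
We call $Q$ *admissible* if $\delta(L,Q)\ge1$, and *semistable* if the minimum is attained at $M=L$.

Given a chain $0=M_0\subset\dots\subset M_k=L$ of primitive sublattices, $Q$ induces a form $Q_j$ on $M_j/M_{j-1}$ by orthogonal projection. We use the following standard facts (see Grayson [4], who builds on work of Stuhler).

(a) If every $Q_j$ is admissible, then so is $Q$.

(b) There is a unique chain, the *canonical filtration* of $Q$, for which the $Q_j$ are semistable and the numbers $\delta(M_j/M_{j-1},Q_j)$ increase strictly. These numbers, repeated according to rank, are the *slopes* $b_1(Q)\le\dots\le b_n(Q)$. One has $b_1(Q)=\delta(L,Q)$ and $\prod b_i(Q)=\det(Q|L)$.

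(c) The points $(\operatorname{rk}M_j,\log\det(Q|M_j))$ of the canonical filtration are the vertices of the lower convex hull of all the points $(\operatorname{rk}M,\log\det(Q|M))$, and each vertex comes from only one sublattice. Consequently the slopes are locally Lipschitz in $Q$, and each $M_j$ stays in the canonical filtration under small changes of $Q$.

**Theorem 1.** *For every lattice $L$ of every rank,*
$$\frac{\delta(L)}{\log4}\ \le\ \rho(L)\ \le\ \frac{e^2}{2\pi}\,\delta(L).$$

*Remark.* 1. An integral lattice has $\delta\ge1$, and a unimodular one has $\delta=1$. Thus $0.72\le\rho\le1.18$ for all unimodular lattices, although their spectral gaps can be of order $n$.

2. Letwin, Reis and Rothvoss [8] have recently related lattice Gaussians to strongly log-concave measures. When such a measure projects to the Haar measure of $T$, the criterion of Bakry and Émery [1] bounds $\rho$ from below. An estimate $\rho\ge c\,\delta$ with a small absolute constant may therefore be accessible by that method too. However, it cannot give more than $c=1/2\pi$, even for the circle. Indeed, if a density $e^{-V}$ with $V''\ge c$ projects to the uniform density on $\mathbb R/2\pi\mathbb Z$, then $e^{-V}\le1/2\pi$, and so $1\le(2\pi)^{-1}\sqrt{2\pi/c}$.

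The lower bound in Theorem 1 comes from the first part of the next theorem.

**Theorem 2.** *Let $L$ be any lattice and $\delta=\delta(L)$.*

(i) *$\|H_t\|_{2\to3}=1$ if $2\delta t\ge\frac43\log2$.*

(ii) *For real $q\ge3$, $\|H_t\|_{2\to q}=1$ if $2\delta t\ge\log q+\frac12\log\log q+1$.*

*Remark.* For $L=\mathbb Z^n$ the exact condition is $2t\ge\log(q-1)$, by [16]. So (ii) is asymptotically optimal as a bound in terms of $\delta$.

Writing a trigonometric polynomial as $H_t(H_{-t}g)$, we obtain the following.

**Corollary.** *Let $L$ be an integral lattice, or more generally one with $\delta(L)\ge1$. If all frequencies $v\in L$ of $g$ satisfy $|v|^2\le\lambda$, then*
$$\|g\|_q\le\bigl(eq\sqrt{\log q}\,\bigr)^{\lambda/2}\|g\|_2\qquad(q\ge3).$$

*Proof of Theorem 1.* Put $t=2\log2/(3\delta)$. The operator $H_{wt}$ is unitary for $\Re w=0$. By Theorem 2 (i), it is a contraction from $L^2$ to $L^3$ for $\Re w=1$. As in [2], we apply Stein's interpolation theorem and get
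$$\|H_{st}g\|_{q(s)}\le\|g\|_2,\qquad \frac1{q(s)}=\frac12-\frac s6\qquad(0\le s\le1).$$
Differentiation at $s=0$ gives
$$\int g^2\log(g^2/\|g\|_2^2)\le6t\int|\nabla g|^2 .$$
Hence $\rho\ge1/(3t)=\delta/\log4$.

For the upper bound, let $M$ be a sublattice of rank $k$ attaining $\delta$. Functions with frequencies in $M$ are functions on a $k$-dimensional flat torus of volume $V=(4\pi^2/\delta)^{k/2}$. Project the Gaussian measure of covariance $\rho^{-1}I_k$ to this torus, and let $g^2$ be its density with respect to Haar measure. Projection increases neither entropy nor Fisher information, so
$$\int g^2\log g^2\ge\log V-\frac k2\log\frac{2\pi e}\rho,\qquad\int|\nabla g|^2\le\frac{k\rho}4 .$$
Now $(\mathrm{LS})_\rho$ yields $\log(2\pi\rho/e\delta)\le1$. ∎

Theorem 2 is proved in the next section, once we know enough about its extremal functions.

## §3. Positivity of extremal functions

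Let $\mathcal C(L)$ be the set of even probability measures $\mu$ on $L$ with the following two properties. First, $\mu(v)=O(e^{-c|v|^2})$ for some $c>0$. Second, the kernel
$$\mathcal K_\mu(u,w)=\mu\Bigl(\frac{u+w}2\Bigr)\mu\Bigl(\frac{u-w}2\Bigr)\qquad(u,w\in L)$$
is positive semidefinite, where $\mu$ is taken to be zero off $L$. This kernel is the joint law of $X+X'$ and $X-X'$, for independent $X,X'$ of law $\mu$. The doubling is Ginibre's device [3]. For lattice Gaussians it was used in [12] to prove inequalities of the kind in the lemma below.

Since $\mathcal K_\mu(u,u)=\mu(u)\mu(0)$, we have $\mu(0)>0$. Put
$$f(\mu)=-\log\mu(0),\qquad\Sigma(\mu)=\mathbb E_\mu XX^{\mathsf T}.$$
For a form $D\ge0$, let $\mu_D$ be the probability measure proportional to $\mu(v)e^{-D[v]}$. Then
$$\frac d{ds}f(\mu_{sD})=-\mathbb E_{\mu_{sD}}D[X].\tag1$$

Centered Gaussian measures on $L$ belong to $\mathcal C(L)$, because their kernels are block diagonal, with a block of rank one for each class modulo $2L$. It follows directly from the definition that the class is preserved by

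- the operation $\mu\mapsto\mu_D$;
- direct products and normalized pointwise products;
- conditioning on a primitive sublattice $M$, written $\mu|M$;
- images under homomorphisms of lattices, and hence convolutions.

The fourth cumulant of $\mu$ is symmetric and multilinear in four linear forms. It therefore defines a linear functional $\kappa$ on quartic forms.

**Lemma.** *Let $\mu\in\mathcal C(L)$. Then*
$$\kappa(p^2)\ge0\quad\text{for every real quadratic form }p.\tag2$$
*For $D\ge0$ and every primitive sublattice $M$,*
$$\Sigma(\mu_D)\le\Sigma(\mu),\qquad\Sigma(\mu|M)\le\Sigma(\mu),\qquad\Sigma(\mu_D)^{-1}\ge\Sigma(\mu)^{-1}+2D,\tag3$$
*the last inequality being read on the span of the support.*

*Proof.* The vectors $X+X'$ and $X-X'$ are uncorrelated, so
$$\operatorname{Cov}\bigl(p(X+X'),p(X-X')\bigr)=2\kappa(p^2).$$
The left side equals $\langle p,\mathcal K_\mu p\rangle\langle1,\mathcal K_\mu1\rangle-\langle p,\mathcal K_\mu1\rangle^2$, which is nonnegative. This proves (2).

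Put $\Sigma_s=\Sigma(\mu_{sD})$. For a vector $\xi$, the quartic $(\xi\cdot X)^2D[X]$ is a sum of squares. By (2), applied to $\mu_{sD}$,
$$\frac d{ds}\Sigma_s[\xi]=-\kappa\bigl((\xi\cdot X)^2D[X]\bigr)-2(\Sigma_sD\Sigma_s)[\xi]\le-2(\Sigma_sD\Sigma_s)[\xi].$$
The first and third inequalities of (3) follow. For the second, take for $D$ the squared distance to the span of $M$, and let $s\to\infty$. ∎

**Proposition 1.** *Let $t>0$, let $q\ge3$ be an integer, and put $m=\|H_t\|_{2\to q}$. There is a function $g\ge0$ with $\|g\|_2=1$ and*
$$H_t\bigl((H_tg)^{q-1}\bigr)=m^qg,\tag4$$
*whose Fourier transform $\hat g$ is proportional to a member of $\mathcal C(L)$.*

*Proof.* We double an extremal function, as Lieb does in [9]. We then replace a kernel by its absolute value, as in Kennedy, Lieb and Shastry [7].

Since $H_t$ is compact and preserves positivity, there is $g_0\ge0$ with $\|g_0\|_2=1$ and $\int(H_tg_0)^q=m^q$. Replacing the Fourier coefficients by their absolute values does not decrease this integral. We thus get $g_1$ with real even coefficients, $\|g_1\|_2=1$ and $\int(H_tg_1)^q=m^q$.

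To $\Psi\in L^2(T\times T)$ attach the kernel on $L\times L$ given by $\mathcal K_\Psi(v+v',v-v')=\hat\Psi(v,v')$, with all other entries zero. Its Hilbert–Schmidt norm is $\|\Psi\|_2$, and
$$\int\bigl((H_t\otimes H_t)\Psi\bigr)^q=\langle\omega,\mathcal K_\Psi^{\otimes q}\omega\rangle,\qquad\omega(u_1,\dots,u_q)=\mathbf 1_{\sum u_i=0}\ e^{-\frac t2\sum|u_i|^2}.$$

The kernel $\mathcal K$ of $g_1\otimes g_1$ is real and symmetric. It is block diagonal modulo $2L$ and even in each variable. The operator $|\mathcal K|=(\mathcal K^2)^{1/2}$ has the same properties. Hence $|\mathcal K|=\mathcal K_\Psi$ for a real function $\Psi$ of norm one, symmetric in its two variables. Since $\mathcal K^{\otimes q}\le|\mathcal K|^{\otimes q}$, we have
$$\|(H_t\otimes H_t)\Psi\|_q\ge m^2 .$$

On the other hand, put $U=(1\otimes H_t)|\Psi|$. Minkowski's inequality gives
$$\|(H_t\otimes H_t)|\Psi|\,\|_q^2\le m^2\Bigl\|\int U(z,\cdot)^2dz\Bigr\|_{q/2}\le m^2\int\|U(z,\cdot)^2\|_{q/2}\,dz\le m^4 .$$
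So equality holds throughout. As the heat kernel is strictly positive, $\Psi$ has constant sign. Its mean is $|\mathcal K|(0,0)\ge0$, so $\Psi\ge0$.

Equality in Minkowski's inequality makes $U$ a product of functions of one variable. The same is then true of $\Psi$, since $H_t$ is injective. By symmetry $\Psi=g\otimes g$, where $g\ge0$ is extremal, and (4) is its Euler–Lagrange equation.

Finally, $\hat g(v)\hat g(0)=|\mathcal K|(v,v)\ge0$, and (4) shows that $\hat g$ has Gaussian decay. Thus $\hat g$ is a multiple of a member of $\mathcal C(L)$. ∎

We call $\mu$ *$\varepsilon$-small* if $\Sigma(\mu)\le\varepsilon G_0^{-1}$ for some admissible form $G_0$. By (3), this property passes to $\mu_D$ and to $\mu|M$.

**Theorem 3.** *For every $\mu\in\mathcal C(L)$ and every admissible form $G$,*
$$-\log\mu(0)\le C\,\mathbb E_\mu G[X]$$
*with $C=4/3$. If $\mu$ is $\varepsilon$-small and $0<\varepsilon\le1/4$, one may take $C=1+\varepsilon$.*

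This will be proved in Section 5.

*Proof of Theorem 2.* Let $G[v]=|v|^2/\delta$, which is admissible, and put $s=2\delta t$. It suffices to treat the smallest $t$ allowed in each part. Constant functions show that $m\ge1$.

(i) Take $g$ from Proposition 1 with $q=3$, and put $\mu=\hat g^2\in\mathcal C(L)$. Integrating (4) over $T$ gives $\|H_tg\|_2^2=m^3\hat g(0)$, that is,
$$3\log m=f(\mu_{sG})-\tfrac12f(\mu).$$
By (1) and Theorem 3, $f(\mu_{sG})\le e^{-3s/4}f(\mu)=\frac12f(\mu)$. Hence $m\le1$.

(ii) Apply Proposition 1 with the exponent $\lceil q\rceil$. Let $\mu\in\mathcal C(L)$ be proportional to the Fourier transform of $H_tg$, and let $\nu$ be its $(\lceil q\rceil-1)$-fold convolution power. Then $f(\nu)\le qf(\mu)$, and (4) says that $\mu=\nu_{sG}$.

By (3), the measure $\nu_{rG}$ is $\frac1{2r}$-small. We use Theorem 3 with $C=4/3$ for $r\le2$, and with $C=1+\frac1{2r}$ for $r\ge2$. Since $s\ge2$, (1) gives
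$$f(\mu)\le\exp\Bigl(-\frac32-\int_2^s\frac{2r\,dr}{2r+1}\Bigr)f(\nu)\le q\,e^{-s}\sqrt{\frac{e(2s+1)}5}\,f(\mu)=\sqrt{\frac{2s+1}{5e\log q}}\,f(\mu).$$
The last factor is less than $1$ for $q\ge3$. Therefore $f(\mu)=0$, the function $g$ is constant, and $m=1$. ∎

## §4. A lower bound for the covariance

Throughout this section $L\subset\mathbb R^n$ has covolume one, and $\mu\in\mathcal C(L)$ has nonsingular covariance $\Sigma$. Implied constants may depend on $L$ and $\mu$.

**Proposition 2.** *Let $\psi:[0,\infty)\to(0,1]$ be continuous and bounded away from zero, with $1-\psi(b)=O(b)$. Suppose that*
$$\mathbb E_\mu e^{-B[X]}\le\prod_{i=1}^n\psi\bigl(b_i(B)\bigr)\tag5$$
*for every positive definite $B$. Then*
$$\frac1{2\sqrt\pi}\int_0^\infty\frac{1-\psi(b)}{b^{3/2}}\,db\ \le\ \frac{\operatorname{tr}\Sigma}n .$$

*Remark.* For $L=\mathbb Z$ and $\psi(b)=\mathbb E e^{-bX^2}$, the conclusion reads $\mathbb E|X|\le\mathbb EX^2$. Thus the proposition is a form, valid in any dimension, of the inequality $|k|\le k^2$ for integers.

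*Proof.* For $x\in\mathbb R$ and a positive definite matrix $P$, put
$$N(x,P)=\sum_{a,a'\in L}\mu(a)\frac{e^{-\frac12P^{-1}[a'+xa]}}{\sqrt{\det2\pi P}}=\sum_{a\in L}\ \sum_{b\in2\pi L^*}\mu(a)\,e^{-\frac12P[b]+ix\,a\cdot b}.\tag6$$
The two sums agree by Poisson summation. The function $N$ has period $1$ in $x$. Also $0<N(x,P)\le N(0,P)$, and $N(0,P)$ is decreasing in $P$.

Let $\langle\,\cdot\,\rangle$ denote the average against the complex weights in the second sum, divided by $N$, and put $y=-ib$. Let $\nu$ be the probability measure on $L\times L$ defined by the first sum, and put $\zeta=a'+xa$. Poisson summation also gives
$$\langle e^{\xi\cdot a+\xi'\cdot y}\rangle=e^{-\frac12P^{-1}[\xi']}\ \mathbb E_\nu\,e^{\xi\cdot a+\xi'\cdot P^{-1}\zeta}.$$
So $(a,y)$ has the same cumulants as the real random vector $(a,P^{-1}\zeta)$, except that the covariance of $y$ is lowered by $P^{-1}$.

Apply (2) and (3) to the measure proportional to $\mu(a)e^{-\epsilon|a'|^2}$ and its tilt by the form $\frac12P^{-1}[\zeta]$, and let $\epsilon\to0$. We find that $\nu$ satisfies (2), and that $(a,\zeta)$ has covariance at most $\Sigma\oplus P$. Consequently the fourth cumulant $\kappa$ of $(a,y)$ satisfies (2). Moreover, for every symmetric matrix $Z$, the matrix
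$$\Phi(x,P,Z)=\bigl\langle(a-\tfrac12Zy)(a-\tfrac12Zy)^{\mathsf T}\bigr\rangle$$
satisfies
$$-\tfrac14ZP^{-1}Z\le\Phi(x,P,Z)\le\Sigma.\tag7$$

By a *path* we mean a piecewise $C^1$ map $r\mapsto P(r)$ on a compact interval, with both $P$ and $\dot P=dP/dr$ positive definite. Its *length at $x$* is
$$\int\bigl(N(x,P)\det\dot P\bigr)^{1/n}dr .$$
Fix $\theta>1$. The *value at $x$* of a path is its length minus $\frac\theta n\operatorname{tr}P_{\rm end}$. Let $\mathcal T(x)$ be the supremum of the values at $x$ of all paths.

We have $0<\mathcal T(0)<\infty$. For positivity, use $N(0,P)\ge(\det2\pi P)^{-1/2}$ on a short ray near the origin. For finiteness, note that $N(0,P)=O(\det(I+P^{-1/2}))$, and that $N(0,P)-1$ decays exponentially in the least eigenvalue of $P$. Hence $N(0,P)\le\det(I+cP^{-1/2})$ for some $c$. By the inequality of arithmetic and geometric means, every length is then at most $\frac1n\operatorname{tr}(P_{\rm end}+2cP_{\rm end}^{1/2})$.

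We estimate $\mathcal T(x)$ from both sides as $x\downarrow0$.

**Lemma.** *For $0\le x\le1$ we have $\mathcal T(x)\ge\mathcal T(0)-\theta x\operatorname{tr}\Sigma/n$.*

*Proof.* Take a path and approximate its derivative in $L^1$. In this way we may replace it by a smooth $\Pi(r)$, $0\le r<\infty$, for which $\dot\Pi$ is positive definite, bounded and integrable, and $\dot\Pi(0)=\Sigma$. With $'=\partial/\partial x$, consider on $0\le x\le1$ the system
$$\dot P=\tfrac12P''+\Phi(x,P,P'),\qquad P(0,r)=P(1,r)=\Pi(r),\qquad P(x,0)=\Pi(0).\tag8$$
The data are compatible at the corners, because $\Phi(0,P,0)=\Phi(1,P,0)=\Sigma$.

We use the standard local theory of semilinear heat equations (see [10]). It provides a maximal solution which is smooth for $r>0$, with $P,P',P'',\dot P$ continuous up to $r=0$. The solution continues as long as $P'$ stays bounded and $P$ stays in a compact set of positive definite matrices.

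Put
$$\beta=\dot P,\qquad A=a-\tfrac12P'y,\qquad K=\langle yA^{\mathsf T}\rangle,\qquad F=\log N(x,P(x,r)).$$
The exponent in the second sum of (6) is $\frac12P[y]-x\,a\cdot y$. Its first two $x$-derivatives are $-A\cdot y$ and $\frac12P''[y]$, and its $r$-derivative is $\frac12\beta[y]$. Expanding covariances of quadratic expressions into cumulants and using (8), we get
$$F'=-\operatorname{tr}K,\qquad F''=\kappa\bigl((A\cdot y)^2\bigr)+\operatorname{tr}K^2+2\dot F.\tag9$$
In the same way, differentiating (8) with respect to $r$ gives
$$2\dot\beta=\mathcal L\beta:=\beta''-\beta'K-K^{\mathsf T}\beta'+2K^{\mathsf T}\beta K+\kappa\bigl(AA^{\mathsf T}\beta[y]\bigr).\tag{10}$$

*The matrix $\beta$ stays positive definite.* We argue as in Hamilton's maximum principle [6]. The claim holds for $x=0,1$. It also holds for $r=0$, where $\beta$ is the covariance of $a$ under $\nu$. On a compact time interval, choose $\epsilon>0$ so that $\gamma=\beta-\epsilon e^{-r}I$ is positive definite on this boundary. By (2) we have $\mathcal LI\ge0$, so $2\dot\gamma>\mathcal L\gamma$.

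Suppose that $\gamma$ first acquires a null vector $\xi$ at $(x_0,r_0)$. Then $\dot\gamma[\xi]\le0$ there. With $K$ evaluated at that point, the function $x\mapsto\gamma[\xi-\frac12(x-x_0)K\xi]$ has a minimum at $x_0$. Hence
$$\gamma''[\xi]-2\xi^{\mathsf T}\gamma'K\xi+\tfrac12\gamma[K\xi]\ge0 .$$
Together with $\gamma\ge0$ and (2), this gives $(\mathcal L\gamma)[\xi]\ge0$, a contradiction.

*The solution exists for all $r$.* By (7),
$$(\partial_r-\tfrac12\partial_x^2)P\le\Sigma,\qquad(\partial_r-\tfrac12\partial_x^2)P^{-1}=-P^{-1}(\Phi+P'P^{-1}P')P^{-1}\le0 .$$
Let $c$ bound the norm of the derivative of $\Pi^{-1}$. The scalar maximum principle and $\beta>0$ yield
$$\Pi(0)\le P\le\Pi(r)+x(1-x)\Sigma,\qquad P^{-1}\le\Pi(r)^{-1}+c\,x(1-x)I.\tag{11}$$
The second inequality gives $P'(0,r)\ge-c\Pi^2$ and $P'(1,r)\le c\Pi^2$. Also $P''=2\beta-2\Phi\ge-2\Sigma$. Thus $P'$ is bounded, and the solution is global.

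*The length element is a supersolution of the heat equation.* Put
$$u=F+\log\det\beta,\qquad\Gamma=\beta^{-1/2}\beta'\beta^{-1/2},\qquad J=\beta^{1/2}K\beta^{-1/2}.$$
Then $u'=\operatorname{tr}(\Gamma-J)$. Multiply (10) by $\beta^{-1}$, take the trace, and use (9). With Hilbert–Schmidt norms, the result is
$$2\dot u=u''+\|\Gamma-J\|^2+\bigl(\|J\|^2-\operatorname{tr}J^2\bigr)+\kappa\bigl(\beta^{-1}[A]\,\beta[y]-(A\cdot y)^2\bigr).$$
By Lagrange's identity, the last quartic is a sum of squares of quadratic forms. So the last two terms are nonnegative, and $2\dot u\ge u''+u'^2/n$. Therefore $\ell=e^{u/n}=(N\det\dot P)^{1/n}$ satisfies
$$2\dot\ell\ge\ell''.$$

We can now finish the lemma. By periodicity, $\ell(0,r)=\ell(1,r)$. Let $k(x,x')\in[0,\frac14]$ be the Dirichlet Green function of $-\partial_x^2$ on $[0,1]$. Then
$$\ell(x,r)-\ell(0,r)\ge-2\int_0^1k(x,x')\,\dot\ell(x',r)\,dx',$$
and so
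$$\int_0^R\ell(x,r)\,dr\ge\int_0^R\ell(0,r)\,dr-\frac12\int_0^1\ell(x',R)\,dx'.$$
By (11), we have $\ell=O(\operatorname{tr}\dot P)$, and this is integrable over $[0,1]\times[0,\infty)$. Hence the last term tends to zero along a sequence $R\to\infty$. In the limit, the path $P(x,\cdot)$ is at least as long at $x$ as $\Pi$ is at $0$. By (11), it stays below $\Pi(\infty)+x\Sigma$. ∎

We turn to the upper bound. Let $\mathcal J$ denote the left side of the inequality in Proposition 2. We claim that
$$\mathcal T(x)\le\mathcal T(0)-x\mathcal J+o(x)\qquad(x\downarrow0).\tag{12}$$
Together with the lemma, this gives $\mathcal J\le\theta\operatorname{tr}\Sigma/n$. The proposition then follows on letting $\theta\downarrow1$.

Put $\eta=x^{1/2n}$ and $p_i(P)=1/b_i(P^{-1})$, so that $\prod p_i=\det P$. Suppose that $P\le\eta I$. Then $p_i=O(\eta)$. Apart from the factor $(\det2\pi P)^{-1/2}$, the terms with $a'\ne0$ in (6) contribute $O(x^2)$. To see this, use Chebyshev's inequality when $|xa|$ exceeds half the minimal length of $L$; otherwise the sum over $a'\neq0$ is $O(e^{-c/\eta})$. Applying (5) to the terms with $a'=0$, we obtain
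$$N(x,P)\le(1+O(x^2))\prod_iw'(p_i),\qquad w(p)=\int_0^p\psi\Bigl(\frac{x^2}{2s}\Bigr)\frac{ds}{\sqrt{2\pi s}},\tag{13}$$
where $w'=dw/dp$. The substitution $b=x^2/2s$ shows that
$$w(p)=\sqrt{\frac{2p}\pi}-\frac x{2\sqrt\pi}\int_{x^2/2p}^\infty\frac{1-\psi(b)}{b^{3/2}}\,db.\tag{14}$$

Next we show that, along any path, the Lipschitz function $W=(\prod_iw(p_i))^{1/n}$ satisfies
$$\dot W\ge\Bigl(\prod_iw'(p_i)\,\det\dot P\Bigr)^{1/n}.\tag{15}$$
At a given time, choose a $P^{-1}$-orthonormal basis adapted to the canonical filtration of $P^{-1}$. Let $\tau_1,\dots,\tau_n$ be the diagonal entries of the form $-\frac d{dr}P^{-1}$ in this basis. Hadamard's inequality gives $\prod\tau_i\ge\det\dot P/\det P$.

By (c), the sum of the $\log p_i$ over one block of the filtration is differentiable, and its derivative is the sum of the corresponding $\tau_i$. The $p_i$ in a block are Lipschitz, and they are equal at the given time. Hence
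$$\frac{\dot W}W=\frac1n\sum_i\frac{p_iw'(p_i)}{w(p_i)}\,\tau_i .$$
The inequality of arithmetic and geometric means now gives (15).

Consider any path. If it stays below $\eta I$, its value is $O(\sqrt\eta)$ by (13) and (15). This is less than the right side of (12) for small $x$. Otherwise, after extending it backwards along a ray if necessary, cut it at the point $P_*$ whose largest eigenvalue is $\eta$. Put
$$W_0=\sqrt{2/\pi}\,(\det P_*)^{1/2n}.$$
The first part has length at most $W(P_*)+O(x^2)$ at $x$, and $W(P_*)\le W_0$.

The value at $x$ of the second part is at most its value $V_*$ at $0$. We have the two bounds
$$V_*\le\mathcal T(0)-W_0,\qquad V_*\le\mathcal T(0)-\eta/n.$$
For the first, attach the ray from the origin to $P_*$, whose length at $0$ is at least $W_0$. For the second, translate the second part by $-sP_*$, which increases $N(0,\cdot)$, and let $s\uparrow1$.

If $W_0\le\eta/2n$, the second bound shows that the whole path has value at most $\mathcal T(0)-\eta/2n+O(x^2)$. This suffices, since $x=o(\eta)$.

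If $W_0>\eta/2n$, then $\det P_*\ge cx$ for a constant $c>0$. Since $p_i(P_*)\le1$ for small $x$, every $p_i(P_*)$ is at least $cx$. By (14), $w(p_i)\le\sqrt{2p_i/\pi}-x\mathcal J+o(x)$, uniformly in the path. The geometric mean is superadditive, so $W(P_*)\le W_0-x\mathcal J+o(x)$. The first bound on $V_*$ completes the proof of (12). ∎

## §5. The mass at the origin

As in [13] and [15], we pass to an extremal case and split it along sublattices when possible. Proposition 2 deals with the case that cannot be split.

*Proof of Theorem 3.* We prove both assertions by induction on the rank $n$, rank zero being trivial. Suppose that $\mu^0$ is a counterexample of rank $n$. By the induction hypothesis its support spans $\mathbb R^n$. Put
$$\Omega=\sup\bigl\{f(\mu^0_D)-C\,\mathbb E_{\mu_D^0}G[X]\ :\ D\ge0,\ G\text{ admissible}\bigr\},$$
so that $0<\Omega\le f(\mu^0)$.

We first show that the supremum is attained. Let $(D_k,G_k)$ be a maximizing sequence, and suppose that $D_k$ is unbounded. Along a subsequence, $\|D_k\|\to\infty$ and $D_k/\|D_k\|\to D_\infty$. Then $M=L\cap\ker D_\infty$ has smaller rank, and $\mu^0_{D_k}(M)\to1$. For $\mu=\mu^0_{D_k}$, the induction hypothesis and (3) give
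$$f(\mu)=f(\mu|M)-\log\mu(M)\le C\,\mathbb E_\mu G_k[X]+o(1).$$
This contradicts $\Omega>0$. So $D_k$ is bounded. The covariances are then uniformly nonsingular, so $G_k$ is bounded as well. A limit point gives a maximizing pair $\mu=\mu^0_D$ and $G$. Write $\Sigma=\Sigma(\mu)$.

Next we show that $Q=\Sigma^{-1}$ is semistable. Let $M_j$ be its canonical filtration, and put $s_i=1/b_i(Q)$, a nonincreasing sequence. Let $g_i$ be the diagonal entries of $G$ in a $Q$-orthonormal basis adapted to the filtration. Since $G$ is admissible, Hadamard's inequality gives $\prod_{i\le r}(g_i/s_i)\ge1$ whenever $r$ is the rank of some $M_j$. By partial summation,
$$\mathbb E_\mu G[X]-\sum_is_i=\sum_i(g_i-s_i)\ge\sum_is_i\log\frac{g_i}{s_i}\ge0.\tag{16}$$

Let $\mu_j$ be the image of $\mu|M_j$ in $M_j/M_{j-1}$. Then $f(\mu)=\sum_jf(\mu_j)$, and $\Sigma(\mu_j)\le Q_j^{-1}$ by (3). If $s$ is the common value of the $s_i$ in the $j$-th block, then $sQ_j$ is admissible. If $\mu$ is $\varepsilon$-small, then $s\le\varepsilon$, so $\mu_j$ is $\varepsilon$-small too. With more than one block, the induction hypothesis would therefore give $f(\mu)\le C\sum s_i$. By (16), this contradicts $\Omega>0$.

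Thus all the $s_i$ equal one number $\sigma^2$. The form $\sigma^2Q$ is admissible, has determinant one, and gives equality in (16). By maximality we may take it for $G$. In $G$-orthonormal coordinates, $L$ has covolume one and
$$\Sigma=\sigma^2I,\qquad f(\mu)=\Omega+nz,\qquad z:=C\sigma^2 .$$
The function $f(\mu_{sI})-C\,\mathbb E_{\mu_{sI}}|X|^2$ on $s\ge0$ is largest at $s=0$. Its derivative there is $-n\sigma^2+C\operatorname{Var}|X|^2$, and $\operatorname{Var}|X|^2\ge2n\sigma^4$ by (2). Hence
$$z\le\tfrac12 .$$

We now verify (5) with
$$\psi(b)=\exp\bigl(-z(1-e^{-b/C})\bigr).$$
Let $B$ be positive definite, and let $0=M_0\subset\dots\subset M_k=L$ now denote its canonical filtration. Write $r_j$ for the rank of $M_j$ and $c_1<\dots<c_k$ for the distinct slopes, and put $c_0=0$. Orthogonal decomposition with respect to $B$ gives $B=\sum c_jB_j$, where $B_j\ge0$ has rank $r_j-r_{j-1}$ and induces an admissible form on $M_j/M_{j-1}$. With $E_j=B_j+\dots+B_k$, we have
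$$B=\sum_j(c_j-c_{j-1})E_j .$$

Let $\pi_j$ be the Euclidean projection onto the span of $M_j$. By (a), the form $|\pi_{j-1}v|^2+E_j[v]$ is admissible. Put $\phi(D)=f(\mu_D)-\Omega$. The definition of $\Omega$ and (3) give
$$\phi(D)\le zr_{j-1}+C\,\mathbb E_{\mu_D}E_j[X]\qquad(D\ge0).$$
By (1), it follows that
$$\phi(D+sE_j)-zr_{j-1}\le e^{-s/C}\bigl(\phi(D)-zr_{j-1}\bigr)\qquad(s\ge0).$$
Start from $\phi(0)=nz$, and apply this with $s=c_j-c_{j-1}$ for $j=k,k-1,\dots,1$, in that order. We obtain
$$\phi(B)\le z\sum_ie^{-b_i(B)/C}.$$
Since $\mathbb E_\mu e^{-B[X]}=e^{\phi(B)-\phi(0)}$, this is (5).

Proposition 2, after the substitution $b=Cs$, now says that
$$S(z):=\frac1{2\sqrt\pi}\int_0^\infty\frac{1-\exp(-z(1-e^{-s}))}{z}\,\frac{ds}{s^{3/2}}\ \le\ \frac1{\sqrt C}.\tag{17}$$
The function $S$ is decreasing. Put $d_k=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-s})^ks^{-3/2}ds$. Then
$$d_1=1,\qquad d_2=2-\sqrt2,\qquad d_3=3-3\sqrt2+\sqrt3,\qquad d_4\le d_3 .$$

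If $C=4/3$, then $z\le\frac12$ gives
$$S(z)\ge1-\frac{d_2}4+\frac{d_3}{24}-\frac{d_4}{192}>0.871>\frac{\sqrt3}2 .$$
If $C=1+\varepsilon$ and $\mu$ is $\varepsilon$-small, then $z\le\varepsilon(1+\varepsilon)$. From $S(z)\ge1-d_2z/2$ and $\varepsilon\le\frac14$ we get
$$C\,S(z)^2\ge1+\varepsilon-d_2\,\varepsilon(1+\varepsilon)^2>1 .$$
Both cases contradict (17). ∎

*Remark.* We expect that $\rho(L)\ge\delta(L)$ always holds, so that the cubic torus is extremal, but we have not proved this. Theorem 2 (ii) confirms its consequence for $\|H_t\|_{2\to q}$ to leading order as $q\to\infty$. Improving the constant in Theorem 3 would not be enough by itself. Gaussian measures on $\mathbb Z$ show that $4/3$ cannot be replaced by $1$, and the interpolation from $q=3$ loses a further factor $2/(3\log2)$ already on the circle.
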